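# The Scalars in Lusztig's Conjecture for Classical Type Groups with Connected Centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be a connected reductive group over $\mathbb F_q$ with connected centre such that $\mathbf G/Z(\mathbf G)$ is simple of type $B$, $C$ or $D$. We determine the scalar relating each almost character to the characteristic function of the corresponding character sheaf. There is no restriction on $q$, on the characteristic, on the rational form or on the support of the sheaf. We also determine the scalars of cuspidal character sheaves in exceptional types in good characteristic.

## 1. Introduction

**1.1.** Let $\mathbf G$ be a connected reductive group over $\overline{\mathbb F}_p$ with connected centre. Let $F$ be a Frobenius endomorphism defining an $\mathbb F_q$-structure, and put $G=\mathbf G^F$. Lusztig conjectured, and Shoji proved [Sh95], that each almost character $R$ of $G$ is a multiple of the characteristic function $\chi_{A,\phi}$ of an $F$-stable character sheaf $A$. To obtain character values from this, one must know which isomorphism $\phi:F^*A\to A$ gives $\chi_{A,\phi}=R$.

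**1.2.** For classical groups the following cases are known.

- Lusztig [Lu86] treated the unipotently supported character sheaves of $\mathrm{SO}_{2n+1}$. Taylor [Ta13] extended this to groups with connected centre, assuming that $p>2$, that $F$ is split, and that $q\equiv1\pmod 4$ in types $C$ and $D$. He asked for the removal of the last two assumptions.
- Shoji treated unipotent characters for odd $p$ [Sh97]. For $p=2$ he treated symplectic groups and the unipotent characters of split orthogonal groups [Sh09].
- Waldspurger [Wa04] treated $\mathrm{Sp}_{2n}$ and $\mathrm O_n$ for sufficiently large $p$ and $q$.

Our main result has none of these restrictions. In 4.4 we attach to each cuspidal character sheaf $A$ an explicit element $g_A\in G$ of its support. The value at $g_A$ determines $\phi$.

**Theorem 1.3.** *Assume that $\mathbf G/Z(\mathbf G)$ is simple of type $B$, $C$ or $D$ and that $F$ does not induce triality. Let $A$ be an $F$-stable cuspidal character sheaf in the series of $s\in\mathbf G^{\star F}$, and let $R$ be its almost character, defined as in 3.3. Then*
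$$R(g_A)=\varepsilon\,q^{(\dim C_{\mathbf G}(g_A)-\dim Z(\mathbf G))/2},$$
*where $\varepsilon=1$ unless $\mathbf G$ is of type $C$ and $q$ is odd. In that case $C_{\mathbf G^\star}(s)$ has type $B_{d^2+d}\times D_{4k^2}$, and*
$$\varepsilon=\begin{cases}(-1)^{k(q-1)/2}&\text{if the factor of type }D\text{ is split or trivial},\\ (-1)^{d+1+k(q-1)/2}&\text{if it is twisted.}\end{cases}$$

**Theorem 1.4.** *Under the same assumptions on $\mathbf G$ and $F$, let $A$ be any $F$-stable character sheaf. The isomorphism $\phi$ for which $\chi_{A,\phi}$ is the almost character of $A$ is given by the explicit rule in 8.3.*

Triality is dealt with in Section 9, together with the cuspidal character sheaves of exceptional groups in good characteristic.

**1.5.** If the support of $A$ contains unipotent elements, then $g_A$ is a split unipotent element. Theorem 1.3 therefore shows that Taylor's congruence on $q$ cannot simply be dropped: for $\mathrm{PSp}_{12}$ and $q\equiv3\pmod4$ the sign is $-1$.

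For large $p$ and $q$, the series of Sections 5 and 6 can also be reached by restriction to the groups studied by Waldspurger. The series of Section 7, in which $F$ interchanges two factors of $C_{\mathbf G^\star}(s)$, cannot be seen on symplectic or orthogonal groups. They occur for every odd $q$, for instance in split special Clifford groups.

We do not treat groups with disconnected centre. In exceptional types we treat neither bad primes nor non-cuspidal sheaves.

**1.6.** Our method is to evaluate $R$ on one element of a Hecke algebra in two ways. Hecke algebras have been used in this manner for exceptional groups by Geck [Ge21] and Hetz [He23]. The description of Bruhat cells by cyclic vectors is Lusztig's [Lu11, Lu14], and Lemma 3.4 is a variant of a computation in [Lu02]. Section 7 modifies the congruence modulo 4 of [Lu86, Ta13]. Section 8 rests on Asai's formula.

## 2. Conventions

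> Until Section 9 we assume that $\mathbf G$ and $F$ are as in Theorem 1.3, with $\mathbf G$ of semisimple rank $n$.

**2.1.** We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\eta$ be the quadratic character of $\mathbb F_q^\times$ if $q$ is odd, and the trivial character if $q$ is even. Let $\pi:\mathbf G_{\rm sc}\to\mathbf G$ be the natural map from the simply connected cover of the derived subgroup. If $p=2$ we regard type $B$ as type $C$, using the bijective exceptional isogeny.

Let $V$ be the natural $\mathbb F_q$-space and $I(V)$ its finite isometry group. The space $V$ carries either a symplectic form $\langle\,,\rangle$ or a quadratic form $Q$ with $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. We write $\mathbb H$ for a hyperbolic plane. If $\dim V$ is odd, we scale $Q$ so that $V=\mathbb H^n\perp\mathbb F_qx$ with $Q(x)=1$.

**2.2.** Class functions are extended linearly to the group algebra. We write $x\doteq y$ if $x=Cq^{N/2}y$, where $C>0$ and $N\in\mathbb Z$ lie in finite sets depending only on $n$.

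## 3. Symbols and Almost Characters

**3.1.** An ordered symbol is a pair $\Lambda=(X,Y)$ of finite subsets of $\mathbb N_0$, taken up to the usual shift. Its defect is $|X|-|Y|$. Let $W_m$ be the Weyl group of type $B_m$ and $W_m'$ its subgroup of type $D_m$. We denote by $\chi_\Lambda$ the character of $W_m$ labelled by the bipartition with $\beta$-sets $X,Y$, where $((m),\emptyset)$ labels the trivial character.

Let $\mathsf Z=X\triangle Y$. Reading $\mathsf Z$ in decreasing order, place its elements alternately in $X_0$ and $Y_0$, starting with $X_0$. Put
$$\Lambda^\sharp=(Y\cap\mathsf Z)\triangle Y_0,\qquad l=\lfloor(|\mathsf Z|-1)/2\rfloor .$$

**3.2.** Unipotent characters $\rho_\Lambda$ are labelled by unordered symbols. The defect is odd in types $B$ and $C$, is $0\bmod4$ in type $D$, and is $2\bmod4$ in type ${}^2D$. For an ordered symbol with $X\ne Y$ and $|\Lambda^\sharp|$ even, the almost character is
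$$R_\Lambda=2^{-l}\sum_{\Lambda'}(-1)^{|\Lambda^\sharp\cap\Lambda'^\sharp|}\rho_{\Lambda'}.\tag{1}$$
The sum is over the unipotent characters whose symbols have the same entries as $\Lambda$ [Lu84a, 4.5, 4.6, 4.18]. If the defect is $0$ or $1$, then $R_\Lambda$ is the average of $\chi_\Lambda(w)R_{\mathbf T_w}(1)$ over $W_m$, or over the appropriate coset of $W'_m$.

In type ${}^2D$, interchanging the rows changes the sign of $R_\Lambda$. We order symbols of non-zero even defect so that the defect is negative.

A symbol is *cuspidal* if one row is empty and the other is $\{0,\dots,N\}$, where $N=2d$ or $N=4k-1$. For such a symbol the sign of $\rho_{(X,Y)}$ in (1) is $(-1)^{|X_0\cap Y|}$, provided that odd defects are taken to be $1\bmod 4$.

**3.3.** Let $s\in\mathbf G^{\star F}$ be semisimple and put $\mathbf H=C_{\mathbf G^\star}(s)$. Let $\epsilon_{\mathbf G}$ denote $-1$ to the power of the $\mathbb F_q$-rank. Let $J$ be the linear map sending a unipotent character of $\mathbf H^F$ to $\epsilon_{\mathbf G}\epsilon_{\mathbf H}$ times its Jordan correspondent. In our groups Jordan decomposition is determined by the multiplicities in Deligne–Lusztig characters, and $J$ commutes with Lusztig induction [FS89], [GM20, Theorem 4.7.2].

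The almost characters of the series are the images under $J$ of products of almost characters, one for each $F$-orbit of simple factors of $\mathbf H$. Factors of type $A$ and degenerate symbols contribute the usual uniform almost characters.

**Lemma 3.4.** *Let $j\geq 0$, and let $w$ have negative cycles of lengths $N,N-2,\dots,N-2j+2$. Summing over all partitions $\{0,\dots,N\}=X\sqcup Y$ with $|Y|=j$, we have*
$$\sum(-1)^{|X_0\cap Y|}\chi_{(X,Y)}(w)=2^j .$$

*Proof.* The case $j=0$ is clear. For $j>0$ apply the Murnaghan–Nakayama rule to the cycle of length $N$. An $N$-hook exists only if $0$ and $N$ lie in different rows. Removing it and shifting gives a partition of $\{0,\dots,N-2\}$, and each such partition arises twice.

If $N\in X$, the weight $(-1)^{|X_0\cap Y|}$ changes by $(-1)^{|Y|+N}$ and the hook has sign $(-1)^{|X|-1}$. If $N\in Y$, both signs are $(-1)^{|Y|}$. As $|X|+|Y|=N+1$, the product is $1$ in both cases. The result follows by induction. ∎

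## 4. Cuspidal Character Sheaves

**4.1.** Let $a\ge b\ge0$. For odd $q$, let $\gamma_{a,b}\subset I(V)$ consist of the elements with the following Jordan blocks.

| | eigenvalue $1$ | eigenvalue $-1$ |
|---|---|---|
| symplectic | $2,4,\dots,2a$ | $2,4,\dots,2b$ |
| orthogonal | $1,3,\dots,2a-1$ | $1,3,\dots,2b-1$ |

For even $q$ we require $a=b$. Then $\gamma_{a,a}$ consists of the unipotent elements with blocks $4,8,\dots,4a$ in the symplectic case, and $2,6,\dots,4a-2$ in the orthogonal case.

For odd $q$ and each block of size $j$ and eigenvalue $\pm1$, put
$$\delta_j^\pm(g)=\eta\big(\langle v,(\pm g-1)^{j-1}v\rangle\big),$$
with the argument halved in the orthogonal case. Here $v\in\ker(\pm g-1)^j$ is any vector for which the argument is non-zero. These signs classify the $I(V)$-classes in $\gamma_{a,b}$. In the orthogonal case their product is the discriminant of $V$.

Call a function on $\gamma_{a,b}$ *alternating* if it is a non-zero multiple of $\prod(\delta_j^\pm)^{e_j^\pm}$, where the exponents $e_j^\pm\in\mathbb Z/2$ alternate along the blocks of each eigenvalue, and $e_2^\pm=1$ in the symplectic case.

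**4.2.** We use the following parts of Lusztig's classification; see [Lu84b], [LS85], [Lu85, §§22–23], [Lu12] and the summary in [Sh09, 3.1].

(a) A cuspidal character sheaf $A$ is, up to shift, a local system of rank one extended by zero. Its support is the preimage of the class of $\mathbf G/Z(\mathbf G)$ determined by some $\gamma_{a,b}$. Hence $|R|$ takes the value claimed in Theorem 1.3 at every rational point of the support.

(b) In type $C$ the rank $n$ is even. In type $D$ the integers $a,b$ are even and congruent modulo $4$.

(c) For odd $q$, the cuspidal local systems on the class of $\gamma_{a,b}$ in $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$ have alternating characteristic functions.

(d) The element $s$ is isolated, and the symbols labelling $R$ are cuspidal.

**4.3.** Let $\mu=(x-1)^{j}(x+1)^{j'}$ have degree $2r$, where $j,j'$ are even in the symplectic case and odd in the orthogonal case. For $c\in\mathbb F_q^\times$, let $B(\mu,c)$ be multiplication by $x$ on $\mathbb F_q[x]/(\mu)$. We give this space the unique invariant form for which $1,x,\dots,x^{r-1}$ span a totally singular subspace and $\langle1,x^r\rangle=c$ (cf. [Lu14, 1.3]).

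Explicitly, $\langle h,h'\rangle$ is $c$ times the sum of the residues at $\pm1$ of $x^{r-1}h(x^{-1})h'(x)\,dx/\mu$. For $c=1$ this form is defined over $\mathbb Z$ and is even, so the construction also applies when $p=2$. For odd $q$, evaluating the residues gives
$$\delta^+_j(B(\mu,c))=\eta(c),\qquad \delta^-_{j'}(B(\mu,c))=\eta((-1)^rc).\tag{2}$$

**4.4.** For odd $q$, let $g_{a,b}\in\gamma_{a,b}$ be the element with
$$\delta_j^+=1,\qquad \delta_j^-=\begin{cases}\eta(-1)^{a+b}&\text{(symplectic)},\\ \eta(-1)^{a+b-1}&\text{(orthogonal)},\end{cases}$$
except that $\delta_1^+=-1$ when $V$ is non-split of even dimension. For even $q$, let $g_{a,a}$ be the orthogonal sum of blocks $B(\mu,1)$ of the sizes given in 4.1. If $V$ is non-split, we replace the block of size $2$ by a transvection of an anisotropic plane.

Now let $(a,b)$ be the type of $A$. If $\det g_{a,b}\neq1$, take its negative. The resulting element lies in the image of $\mathbf G_{\rm sc}^F$: in the orthogonal case, the blocks with eigenvalue $-1$ are even in number and have equal discriminants. Choose a preimage in $\mathbf G_{\rm sc}^F$, unipotent if $b=0$, and let $g_A$ be its image under $\pi$.

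**4.5.** Call the groups $\mathrm{CSp}(V)$, $\mathrm{SO}_{2n+1}$ and $\mathrm{CSO}(V)$ *standard* for odd $q$, and the groups $\mathrm{Sp}(V)$ and $\mathrm{SO}(V)$ standard for even $q$. They have connected centre. For orthogonal $V$ and odd $q$, let $z_0$ generate the kernel of $\mathrm{Spin}(V)\to\mathrm{SO}(V)$.

**Lemma 4.6.** *One of the following holds.*

1. *The function $R\circ\pi$ is the pullback of a cuspidal almost character of the standard group, with the same symbols.*
2. *The element $\pi(z_0)$ acts by $-1$ in the series, and $F$ interchanges two simple factors of $\mathbf H$.*

*Proof.* Let $\mathbf G_0$ be the standard group and let $\bar s$ be the image of $s$ in $(\mathbf G_{\rm sc})^\star$. If $V$ is symplectic or $q$ is even, then $\bar s$ lifts to $\mathbf G_0^{\star F}$. Otherwise the obstruction to lifting is the value of the central character at $\pi(z_0)$.

If this value is $-1$, a lift $t$ of $\bar s$ to $\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n}$ satisfies $F(t)=-t$. We have $t^2=1$ because $s$ is isolated, so (2) holds.

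Suppose that $s_0$ is a rational lift. The fibre product of $\mathbf G$ and $\mathbf G_0$ over their adjoint group has connected centre, and its rational points map onto those of both factors. In its dual, $s$ and $s_0$ differ by a rational central element. The two inflated series therefore differ by a linear character that is trivial on $\mathbf G_{\rm sc}^F$. The labels agree because they are determined by Deligne–Lusztig multiplicities. ∎

## 5. Averaging over Bruhat Cells

> In this section and the next we assume that $\mathbf G$ is standard.

**5.1.** For a class function $\rho$ on $G$ we define a class function $\hat\rho$ on $I(V)$. If $\dim V$ is odd, we extend $\rho$ so that $\hat\rho(-g)=\hat\rho(g)$. Otherwise we restrict $\rho$ to $G\cap I(V)$ and induce to $I(V)$.

By 4.2, the function $\hat R$ is supported on $\pm\gamma_{a,b}$, is alternating on $\gamma_{a,b}$ when $q$ is odd, and satisfies $\hat R(g_{a,b})\doteq R(g_A)\neq0$. Define $\omega=\pm1$ by $\hat R(-g)=\omega\hat R(g)$.

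**5.2.** Write $V=\mathbb H^r\perp V'$, with hyperbolic basis satisfying $\langle v_i,v_i'\rangle=1$. Let
$$P_r=U_r\rtimes\big((\mathbb F_q^\times)^r\times I(V')\big)$$
be the stabiliser of the flag defined by $v_1,\dots,v_r$. For $i<r$ let $n_i$ interchange the indices $i$ and $i+1$. Let $n_r$ send $v_r\mapsto v_r'$ and $v'_r\mapsto\mp v_r$, with the upper sign in the symplectic case. Put $\dot w_r=n_1\cdots n_r$.

For a class function $\varphi$ on $I(V)$ and $e\in\{0,1\}$, define a class function on $I(V')$ by letting $(D_{r,e}\varphi)(g')$ be the average of
$$\eta(t_1\cdots t_r)^e\,\varphi(u\dot w_rtg'u')\qquad\big(u,u'\in U_r,\ t\in(\mathbb F_q^\times)^r\big).$$

Call a pair $(g,v)$ *admissible* if $v,gv,\dots,g^{r-1}v$ span a totally singular space $E$ and $c=\langle v,g^rv\rangle\ne0$. Then $v,\dots,g^{2r-1}v$ span a non-degenerate space of dimension $2r$. The map $g:E^\perp\cap g^{-1}E^\perp\to E^\perp$ induces an isometry $g_v$ of $E^\perp/E$.

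An element $g$ lies in $P_r\dot w_rP_r$ exactly when $(g,v_1)$ is admissible and the vectors $g^iv_1$ define the given flag. For $g=u\dot w_rtg'u'$ we have $c=t_1\cdots t_r$ and $g_v=g'$. Summing over all flags therefore gives, for every class function $\varphi'$ on $I(V')$,
$$\frac1{|I(V')|}\sum_{g'}(D_{r,e}\varphi)(g')\varphi'(g')\doteq\frac1{(q-1)|I(V)|}\sum_{(g,v)\text{ admissible}}\eta(c)^e\varphi(g)\varphi'(g_v).\tag{3}$$

**Lemma 5.3.** *Let $\varphi$ be supported on $\gamma_{a,b}$, let $\mu$ be the minimal polynomial of these elements, and put $r=\lfloor\deg\mu/2\rfloor\geq1$.*

*(a) If $V$ is symplectic or $b>0$, then*
$$(D_{r,e}\varphi)(g')\doteq\frac1{q-1}\sum_{c\neq0}\eta(c)^e\,\varphi(B(\mu,c)\oplus g').$$

*(b) If $V$ is orthogonal and $b=0$, then $D_{r,e}\varphi$ is supported on $\gamma_{a-1,1}$. For $g'=(-1)\oplus g''$ in this set,*
$$(D_{r,e}\varphi)(g')\doteq\eta(c)^e\,\varphi(J_c\oplus g''),\qquad\text{where }\eta(c)=\eta(-1)^r\delta_1^-(g').$$
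*Here $J_c$ is a unipotent block of size $2r+1$ with $\delta^+_{2r+1}=\eta(c)$.*

*Proof.* Let $(g,v)$ be admissible with $g\in\gamma_{a,b}$.

(a) As $\deg\mu=2r$, the span of $v,\dots,g^{2r-1}v$ is $g$-stable, and $g$ acts on it as $B(\mu,c)$. On its orthogonal complement $g$ acts as $g_v$. By Witt's theorem this block has $|I(V)|/|I(V')|$ isometric embeddings in $V$. Now apply (3).

(b) Here $q$ is odd and $\mu=(x-1)^{2r+1}$. The cyclic space generated by $v$ cannot have dimension $2r$, since a non-degenerate orthogonal unipotent block has odd size. Thus it has dimension $2r+1$. Its form is determined by $c$, and
$$\langle v,(g-1)^{2r}v\rangle=\langle v,(g-2+g^{-1})^rv\rangle=2c.$$
So this space is non-degenerate, and it is $J_c$.

The line that it contributes to $E^\perp/E$ represents $Q((g-1)^rv)=(-1)^rc$. The isometry $g_v$ acts on this line by $-1$, because $\det\dot w_r=-1$. Finally, the factor $\frac12$ obtained by summing over a square class of $c$ matches the equality $|C(g')|=2|C(g'')|$. Now apply (3). ∎

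**5.4.** We iterate the lemma. One step replaces $(a,b)$ by $(a-1,b-1)$ if $b>0$. If $b=0$, it gives $(a-1,0)$ in the symplectic case and $(a-1,1)$ in the orthogonal case. The successive values of $r$, which we call *cycles*, are:

- symplectic: $a+b,\ a+b-2,\ \dots,\ a-b+2$, followed by $a-b,\ a-b-1,\ \dots,\ 1$;
- orthogonal: $a+b-1,\ a+b-3,\ \dots,\ a-b+1$, followed by each of the positive integers $a-b-1,\ a-b-3,\ \dots$ twice.

We give each cycle a *colour* $e\in\{0,1\}$. For even $q$ all colours are $0$. For odd $q$, in a step of type (a) we take $e$ to be the sum of the exponents $e_j^\pm$ of the blocks being removed. By (2) the summand in Lemma 5.3(a) is then independent of $c$, so we may take $c=1$.

In a step of type (b) either colour may be used. The new block then has exponent $e_1^-=e+e^+_{2a-1}$, so the following step has colour $e+1$.

By (2) and 4.4, each step preserves the property of being alternating. It also carries the value at the element $g_{a,b}$, up to $\doteq$, to the value at the corresponding element in smaller rank.

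In the symplectic case the colour of $r$ is its parity. In the orthogonal case the first $b$ cycles share a colour, and each later pair has one cycle of each colour. Thus the cycles of a given colour form a string $N,N-2,\dots$ ending in $2$ or $1$. By 4.2(b), every string of odd cycles has even length. In type $C$ we write the two strings as $2d,\dots,2$ and $4k-1,\dots,1$.

**5.5.** We shall stop the iteration at a small space $V_0$ and pair with a cuspidal character $\sigma$ of $I(V_0)$. Two non-trivial characters are needed, both for odd $q$.

Fix $\tau$ with $\tau^2=\eta(-1)q$. Let $\sigma_2$ be the cuspidal character of $\mathrm{SL}_2(q)$ of degree $(q-1)/2$ whose value at a regular unipotent element is $\frac12(-1+\tau\delta_2^+)$. On it $-1$ acts by $-\eta(-1)$.

Next let $V_0$ be the space of $2\times2$ matrices with $Q=\det$. The kernel of the spinor norm in $I(V_0)$ is generated by $(\mathrm{SL}_2(q)\times\mathrm{SL}_2(q))/\pm1$ and the reflection in the identity matrix, which interchanges the two factors. Extend $\sigma_2\boxtimes\sigma_2$ to this kernel by letting the reflection act as the flip, and induce to $I(V_0)$. We obtain an irreducible character $\sigma_4$ of degree $(q-1)^2/2$ with the following properties.

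- Its value on the reflection in $y$ is $q-1$ if $Q(y)$ is a square, and $0$ otherwise.
- Its value on $\gamma_{2,0}$ is $\frac12(1+\eta(-1)q\,\delta_3^+)$. Indeed, the class with $\delta_3^+=\delta_1^+=1$ contains the diagonal regular unipotent elements.
- On it $-1$ acts by $-\eta(-1)$.

**5.6.** We distinguish six cases. The last two columns of the table will be used in Section 6.

| case | condition | $V_0$ | $\sigma$ | $\kappa$ | $\nu_0,\ \nu_1$ | $h_0,\ h_1$ |
|---|---|---|---|---|---|---|
| $B$ | | line | $1$ | $1$ | $1,\ \eta(-1)$ | $1,1$ |
| $C^+$ | $\omega=1$ or $a=b$ | $0$ | $1$ | $1$ | $1,\ \tau$ | $1,0$ |
| $C^-$ | $\omega=-1$, $a>b$ | plane | $\sigma_2$ | $\bar\tau$ | $-q,\ \tau$ | $1,2$ |
| $D^+$ | split; $\omega=1$ or $a=b$ | $0$ | $1$ | $1$ | $1,\ 1$ | $0,0$ |
| $D^-$ | split; $\omega=-1$, $a>b$ | $\mathbb H^2$ | $\sigma_4$ | $\eta(-1)$ | $q,\ \eta(-1)q$ | $2,2$ |
| ${}^2D$ | non-split | anisotropic plane | $1$ | $1$ | $1,\ q$ | $2,0$ |

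In case ${}^2D$ with $q$ odd we may multiply $R$ by a linear character extending the spinor norm, since this does not change $R(g_A)$. Doing so changes $\omega$ and the colour of the first $b$ cycles. We arrange that $\omega=1$ if $a>b$, and that all colours are $0$ if $a=b$. In either situation we may take the last cycle to have colour $0$.

Discard the last cycle in cases $C^-$ and ${}^2D$, and the last two cycles in case $D^-$. Let $(r_1,e_1),\dots,(r_t,e_t)$ be the remaining coloured cycles. Then $V=\mathbb H^m\perp V_0$, where $m=\sum r_i$.

Let $P_m=U\rtimes((\mathbb F_q^\times)^m\times I(V_0))$. Let $\theta=(\theta_1,\dots,\theta_m)$ be the character of $(\mathbb F_q^\times)^m$ which is $\eta^{e_i}$ on the coordinates of the $i$th cycle. Let $1_\theta$ be the idempotent of $\mathbb CP_m$ belonging to $\theta\boxtimes\sigma$. Finally, let $\dot w$ be the product of the elements $\dot w_{r_i}$, placed on consecutive coordinates.

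**Proposition 5.7.** $\hat R(1_\theta\dot w1_\theta)\doteq\sigma(1)\,\kappa\,R(g_A)$. *In particular this value is non-zero.*

*Proof.* Suppose that $a>b$. By 5.4 and 5.5, the element $-1$ acts on $\theta\boxtimes\sigma$ by $\omega$. Hence the parts of $\hat R$ on $\gamma_{a,b}$ and on $-\gamma_{a,b}$ contribute equally. So in all cases we may replace $\hat R$ by its part $\varphi$ on $\gamma_{a,b}$.

In 5.2 the group $I(V')$ normalises $U_r$ and commutes with $\dot w_r$. Therefore
$$\varphi(1_\theta\dot w1_\theta)=\sigma(1)\,\big\langle D_{r_t,e_t}\cdots D_{r_1,e_1}\varphi,\ \sigma\big\rangle_{I(V_0)}.$$
By 5.4 the iterated function is, up to $\doteq$, the product of $R(g_A)$ with:

- $\delta_2^+$ on the regular unipotent elements, in case $C^-$;
- $\delta_3^+$ on $\gamma_{2,0}$, in case $D^-$;
- the indicator function of the reflections, in case ${}^2D$;
- the indicator function of the identity, otherwise.

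Pairing with $\sigma$ gives $\kappa$, by 5.5. ∎

## 6. Hecke Algebras

**6.1.** Let $T_i=|U|^{-1}\sum_{x\in Un_iU}x$ for $1\le i\le m$. These elements satisfy the braid relations of type $B_m$. For the moment allow $\theta$ to be any permutation of the character in 5.6. The usual calculation in $\mathrm{GL}_2$ gives, for $i<m$,
$$T_i^21_\theta=\begin{cases}\big(q+(q-1)\theta_i(-1)T_i\big)1_\theta&\text{if }\theta_i=\theta_{i+1},\\ q\,1_\theta&\text{otherwise.}\end{cases}$$

To compute $T_m^2$ we work in $\mathbb H\perp V_0$. An element $u$ of the unipotent radical is determined by $uv_m'=v_m'+y+zv_m$, where $y\in V_0$, and $z=-Q(y)$ in the orthogonal case. For $g=n_mun_m$ we have $\langle v_m,gv_m\rangle=z$. If $z\ne0$, then $g_{v_m}$ is the map
$$t_{y,z}:x\mapsto x+z^{-1}\langle x,y\rangle y.$$
The terms with $z=0$ and $y\neq0$ vanish, because $\sigma$ is cuspidal. Hence
$$T_m^21_\theta=\big(q_m\theta_m(\mp1)+\lambda T_m\big)1_\theta,\qquad \lambda=\frac1{\sigma(1)}\sum_{y,\ z\ne0}\theta_m(z)\,\sigma(t_{y,z}).$$
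Here $q_m=q^{\dim V_0+1}$ in the symplectic case, and $q_m=q^{\dim V_0}$ in the orthogonal case.

Insert the values from 5.5, noting that $\delta_2^+(t_{y,z})=\eta(z)$ in the symplectic case when $y\neq0$. For $\theta_m=\eta^e$ we obtain
$$\lambda=\nu_e(q^{h_e}-1),\qquad q_m\theta_m(\mp1)=\nu_e^2q^{h_e},$$
with $\nu_e$ and $h_e$ as in the table. For example, in case $C^-$ the two values of $\lambda$ are $-q(q-1)$ and $\tau(q^2-1)$. In case $D^-$ we have $\lambda=\theta_m(-1)(q^3-q)$.

**6.2.** Define $\tilde T_m1_\theta=\nu_e^{-1}T_m1_\theta$, where $\theta_m=\eta^e$. For $i<m$, define $\tilde T_i1_\theta$ to be $\theta_i(-1)T_i1_\theta$ if $\theta_i=\theta_{i+1}$, and $q^{-1/2}T_i1_\theta$ otherwise. The braid relations still hold, since both sides of each relation are rescaled by the same factors.

The generators that cross different colours are now involutions, and the braid relations allow them to be moved past all the others. Let $m_e$ be the number of coordinates of colour $e$. It follows that the products preserving $\theta$ span a quotient of the Hecke algebra $\mathcal H$ of $W_{m_0}\times W_{m_1}$. The parameters of $\mathcal H$ are $q$ for the transpositions and $q^{h_0},q^{h_1}$ for the sign changes.

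Return to the character $\theta$ of 5.6. A cycle on the coordinates $i+1,\dots,i+r$ has the reduced expression
$$n_{i+1}\cdots n_{m-1}\,n_m\,n_{m-1}\cdots n_{i+r},$$
and the lengths of the cycles add. Crossings with later coordinates occur twice each. Thus
$$1_\theta\dot w1_\theta\doteq\nu\,\tilde T,\qquad \nu=\prod_{i=1}^t\eta(-1)^{e_i(r_i-1)}\nu_{e_i}.\tag{4}$$
Here $\tilde T$ is a word, independent of $q$, in the standard generators of $\mathcal H$. It specialises at $q=1$ to an element of $W_{m_0}\times W_{m_1}$ whose negative cycles are the coloured cycles of 5.6.

In case $B$ all $r_i$ are even. In the other cases the cycles of colour $1$ are odd, and their number is odd exactly in cases $C^-$ and $D^-$. Therefore
$$\nu\doteq\begin{cases}\tau^{2k}&\text{in case }C^+,\\ (-1)^d\tau^{2k-1}&\text{in case }C^-,\\ \eta(-1)&\text{in case }D^-,\\ 1&\text{otherwise.}\end{cases}\tag{5}$$

**6.3.** By Proposition 5.7, some character of the series of $s$ lies over the Harish-Chandra series of $\theta\boxtimes\sigma$. This identifies $\mathbf H$. It has one factor for each colour $e$, of type $D_{m_e}$ if $h_e=0$, of type $B_{m_e}$ or $C_{m_e}$ if $h_e=1$, and of type ${}^2D_{m_e+1}$ if $h_e=2$. The cuspidal symbol of this factor has entries $0,\dots,N$, where $N$ is the longest cycle of colour $e$. In particular $d$ and $k$ agree with Theorem 1.3, and $\epsilon_{\mathbf G}\epsilon_{\mathbf H}=-1$ only in case $C^-$.

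Let $\mathcal H'\subseteq\mathcal H$ be obtained by passing to type $D$ in each factor with $h_e=0$. Such a factor has an even number of cycles, so $\tilde T\in\mathcal H'$.

By [Lu84a, Theorem 8.6], $\mathcal H'$ is the Hecke algebra of the Harish-Chandra series of $G$ that corresponds to the principal series of $\mathbf H^F$. Our generators are its standard ones, since these are characterised by their supports and their quadratic relations. The simple modules are determined by their parabolic multiplicities [BC72], and $J$ commutes with Harish-Chandra induction. So the character $\rho$ with symbols $(\Lambda_0,\Lambda_1)$ of defects $(h_0,h_1)$ corresponds to the module $E_{\Lambda_0}\otimes E_{\Lambda_1}$ deforming $\chi_{\Lambda_0}\boxtimes\chi_{\Lambda_1}$. Characters with other defects lie in other Harish-Chandra series.

Now decompose $1_\theta\hat\rho$ according to the cuspidal characters of the Levi subgroup of $G$ that lie over $\theta\boxtimes\sigma$ and belong to the series of $s$. These characters are all conjugate under the normaliser of the Levi subgroup. Hence, for non-degenerate symbols, $1_\theta\hat\rho$ consists of $C\sigma(1)$ copies of $E_{\Lambda_0}\otimes E_{\Lambda_1}$, where $C$ is bounded and independent of $\rho$.

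Using 3.2 we conclude that
$$\hat R(\tilde T)\doteq\sigma(1)\,\epsilon_{\mathbf G}\epsilon_{\mathbf H}\,\Pi(q),\tag{6}$$
where
$$\Pi(q)=\sum_{\Lambda_0,\Lambda_1}\operatorname{sgn}(\Lambda_0)\operatorname{sgn}(\Lambda_1)\operatorname{Tr}(\tilde T,E_{\Lambda_0}\otimes E_{\Lambda_1}).$$
The sum is over the ordered symbols of defects $h_0,h_1$ that have the same entries as the two cuspidal symbols, and $\operatorname{sgn}(X,Y)=(-1)^{|X_0\cap Y|}$. The function $\Pi$ is a real polynomial independent of $q$. By Lemma 3.4 we have $\Pi(1)=2^t$.

**Proof of Theorem 1.3 in case (1) of Lemma 4.6.** Proposition 5.7, together with (4) and (6), gives
$$\kappa\,R(g_A)\doteq\epsilon_{\mathbf G}\epsilon_{\mathbf H}\,\nu\,\Pi(q).$$
By 4.2(a) this implies $|\Pi(q)|\doteq1$. The same holds, with the same polynomial $\Pi$, when $F$ is replaced by any odd power. So $\Pi^2$ agrees with a fixed monomial at infinitely many points, and $\Pi$ is a monomial. As $\Pi(1)>0$, we get $\Pi(q)>0$.

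Now (5) and the table give $R(g_A)\doteq\eta(-1)^k$ in case $C^+$, and $R(g_A)\doteq(-1)^{d+1}\eta(-1)^k$ in case $C^-$. In all other cases $R(g_A)\doteq1$. The absolute value is given by 4.2(a). ∎

## 7. Interchanged Factors

> In this section we assume that case (2) of Lemma 4.6 holds.

**7.1.** The group $\mathbf H$ has two factors of type $C_m$ with $m=d^2+d$, or two factors of type $D_m$ with $m=4k^2$. Put $N=2d$ or $N=4k-1$ respectively, and put $a=N+1$. Then $\dim V=a^2$, $n=2m$, and $m$ is even.

Let $u\in G$ be the unipotent element defined by $g_{a,0}$, and let $d_u$ be the dimension of its Springer fibre. The almost characters in the family of $R$ are the functions $J(R_\Lambda)$, where $\Lambda$ partitions $\{0,\dots,N\}$ and $S=\Lambda^\sharp$ has even cardinality. Put $h(S)=J(R_\Lambda)(u)$, and let $l=\lfloor N/2\rfloor$ be as in 3.1.

**Lemma 7.2.** *Every irreducible character $\rho$ in the series satisfies $\rho(u)\in2^l\mathbb Z$.*

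*Proof.* All Jordan blocks of $u$ have odd size, so the generators of $\langle u\rangle$ all have the same invariants $\delta_j^+$. They are therefore conjugate under $\mathrm{SO}(V)^F$. Since $Z(\mathbf G)$ is connected, they are conjugate in $G$. Thus $\rho(u)\in\mathbb Z$.

The $2l+1$ largest blocks have the same discriminant. So the isometries acting by $-1$ on an even number of these blocks, and trivially elsewhere, lift to $\mathrm{Spin}(V)^F$. The lifts form a group of order $2^{2l+1}$ that centralises $u$. This group is extraspecial with centre $\langle z_0\rangle$, because the blocks have odd dimension.

As $z_0$ acts by $-1$, each eigenspace of $u$ in $\rho$ has dimension divisible by $2^l$. Hence the rational number $\rho(u)/2^l$ is an algebraic integer. ∎

**Lemma 7.3.** *If $\Lambda$ has defect $0$ or $1$, then $h(S)=q^{d_u}\prod_{i\in S}\delta^+_{2i+1}(u)$.*

*Proof.* Let $(\alpha,\beta)$ be the bipartition of $\Lambda$. A torus of type $w\in W_m$ in $\mathbf H$ has type $w^{(2)}$ in $\mathbf G^\star$, where $w^{(2)}$ is obtained by doubling each cycle length and keeping the signs. So $h(S)$ is the average of $\chi_\Lambda(w)Q_{w^{(2)}}(u)$, where $Q_{w^{(2)}}$ is the Green function. Expanding in characters of $W_n$ gives
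$$h(S)=\sum_{\alpha',\beta'}\langle s_\alpha[p_2],s_{\alpha'}\rangle\,\langle s_\beta[p_2],s_{\beta'}\rangle\,R_{(\alpha',\beta')}(u).$$
Here $R_{(\alpha',\beta')}$ is the uniform unipotent almost character of $G$, and $s_\alpha[p_2]$ is the Schur function in the squared variables. We have $s_\alpha[p_2]=s_{2\alpha}+{}$terms that are smaller in the dominance order.

Under the Springer correspondence, $(2\alpha,2\beta)$ has symbol $(2X,2Y)$, with entries $0,2,\dots,2N$. It therefore belongs to the class of $u$. Every strictly dominated pair belongs to a class of smaller dimension [Au03, Theorem 4.4], so its almost character vanishes at $u$. Thus $h(S)=R_{(2\alpha,2\beta)}(u)$.

The element $u$ is split in Shoji's sense. By [Sh07, Theorems 4.2 and 4.3] the last value is $q^{d_u}$ if $V$ is split. If $V$ is non-split, it is $q^{d_u}$ when $0\in Y$, this being the preferred extension, and $-q^{d_u}$ when $0\in X$. In the non-split case $0\in X$ exactly when $0\in S$, and $\delta_1^+(u)=-1$. ∎

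**Proof of Theorem 1.3 in case (2) of Lemma 4.6.** By (1) and Lemma 7.2, there are integers $c_T$ with
$$h(S)=\sum_Tc_T(-1)^{|S\cap T|}.$$
Hence $S\mapsto h(S)-h(\emptyset)$ is a homomorphism from the group of even subsets to $2\mathbb Z/4\mathbb Z$. This group is generated by the sets $\{i,i+1\}$, whose symbols have defect $0$ or $1$. So the formula of Lemma 7.3 holds modulo $4$ for every $S$.

For the cuspidal symbol in type $D$ we have $S=X_0$, which does not contain $0$. In type $B$ all the signs $\delta_j^+(u)$ equal $1$. Thus in both types
$$R(u)\equiv q^{d_u}\pmod4 .$$
In particular $u$ lies in the support of $A$, so $u=g_A$. By 4.2(a) the integer $R(u)$ equals $\pm q^{d_u+m}$. As $m$ is even, the sign is $+$. ∎

## 8. Arbitrary Character Sheaves

**Lemma 8.1** (Asai). *Let $\mathbf K$ be of type $B$, $C$ or $D$. Let $\mathbf M_\pm$ be a Levi subgroup consisting of a torus of order $q^r\mp1$ and a classical factor of corank $r$. If $\Lambda$ has non-zero defect, then*
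$$R_{\mathbf M_\pm}^{\mathbf K}(R_\Lambda)=\sum_{\Lambda'}(-1)^{\rm leg}(\pm1)^{i}R_{\Lambda'}.$$
*Here $\Lambda'$ is obtained by adding an $r$-hook, of the indicated leg length, to row $i\in\{0,1\}$ of $\Lambda$.*

*Proof.* We check that the signs are correct in our conventions. The right-hand side defines a linear map $\Phi_\pm$ on the span of all non-degenerate families. The Fourier transform (1) converts it into an operator adding $r$-hooks, respectively $r$-cohooks, with signs [LTT, Theorem 3.1]. Thus $\Phi_\pm(\rho_\Lambda)$ is a signed sum of the characters so obtained. By Asai's theorem [GM20, Theorem 4.6.9], $R^{\mathbf K}_{\mathbf M_\pm}(\rho_\Lambda)$ is a signed sum of the same characters.

Both maps commute with uniform projection. They agree on uniform functions, by transitivity of induction and the Murnaghan–Nakayama rule. Each family contains at most two terms of the sum. Two distinct characters in a family have distinct uniform projections with the same positive coefficient on the special almost character, so these projections are linearly independent. Hence the two sets of signs agree. ∎

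**8.2.** Let $R$ be the almost character of an $F$-stable character sheaf $A$ in the series of $s$. To each $F$-orbit of simple factors of $\mathbf H$ we attach the following data.

- If the label is a symbol $\Lambda$ of non-zero defect, take the group $W_m$ and its character $\chi_\Lambda$. To $w\in W_m$ attach the Levi subgroup consisting of a torus of type $w$ and the classical group whose cuspidal symbol has the defect of $\Lambda$.
- Otherwise take the Weyl coset and the character defining the uniform almost character. To $w$ attach the maximal torus of type $w$.

Taking products gives a set $\mathcal W$, a function $\chi$ on $\mathcal W$, and Levi subgroups $\mathbf M_w\le\mathbf H$. Let $\mathbf L_w\le\mathbf G$ be dual to $C_{\mathbf G^\star}(Z^\circ(\mathbf M_w))$, and let $R_w$ be its cuspidal almost character in the series of $s$.

The group $\mathbf L_w$ has connected centre. It has no factor of type $A$, since $s$ is isolated in its dual and $\mathbf M_w$ has no such factor. So either $\mathbf L_w$ is a torus and $R_w$ is a linear character, or $R_w$ is given by Theorem 1.3.

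**8.3.** Let $A_w$ be the cuspidal character sheaf of $\mathbf L_w$ corresponding to $R_w$. Normalise $F^*A_w\to A_w$ so that the characteristic function takes the value of Theorem 1.3 at $g_{A_w}$, or the value $1$ at the identity if $\mathbf L_w$ is a torus. Let $K_w$ be the induced complex on $\mathbf G$, with the induced isomorphism. The rule is as follows.

> Choose $w$ with $\chi(w)\ne0$. Normalise $\phi:F^*A\to A$ so that Frobenius has trace $\chi(w)$ on the multiplicity space $\operatorname{Hom}(A,K_w)$.

**Proof of Theorem 1.4.** Iterating Lemma 8.1 reproduces the Murnaghan–Nakayama rule for $W_m$. Applying $J$, we obtain
$$R_{\mathbf L_w}^{\mathbf G}(R_w)=\sum_{\chi'}\chi'(w)R_{\chi'},\qquad\text{and hence}\qquad R=\frac1{|\mathcal W|}\sum_{w\in\mathcal W}\chi(w)\,R_{\mathbf L_w}^{\mathbf G}(R_w).$$
In the first sum, $R_{\chi'}$ runs over the almost characters having the same data $\mathcal W$ and $\mathbf M_w$ as $R$.

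The function $R_{\mathbf L_w}^{\mathbf G}(R_w)$ is the characteristic function of $K_w$. This is [Lu90, Proposition 9.2], which holds for all $q$ when the centre is connected [Sh96]. Its component along $A$ is therefore $\chi(w)R$. That component is also $\chi_{A,\phi}$ times the trace of Frobenius on $\operatorname{Hom}(A,K_w)$. So the rule can be satisfied, and it gives $\chi_{A,\phi}=R$. ∎

## 9. Triality and Exceptional Types

> We now assume that $\mathbf G$ is simple and adjoint, and that either $G$ has type ${}^3D_4$, or $\mathbf G$ is exceptional and $p$ is good.

**9.1.** In these types every cuspidal character sheaf is, up to twisting by a local system of rank one, unipotent [Lu85, §§19–21]. Let $A$ be an $F$-stable unipotent cuspidal character sheaf. It is given by a local system $\mathscr E$ of rank one on a distinguished class $\gamma$. Let $R$ be its almost character.

Fix an $F$-stable Borel subgroup $\mathbf B=\mathbf T\mathbf U$. By [Lu14, Theorem 0.3] there is an elliptic element $w$ of the Weyl group, of minimal length in its class, such that $\gamma\cap\mathbf Bw\mathbf B$ is a single $\mathbf B$-orbit. If $F$ is non-split then $\gamma$ is regular, and we take $w$ to be an $F$-stable Coxeter element. By Lang's theorem the orbit has rational points.

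The following formula fixes the scalar of $A$, since the character tables of the Hecke algebras are known. Cases of it appear in [Ge21] and [He23].

**Proposition 9.2.** *For every $g\in(\gamma\cap\mathbf Bw\mathbf B)^F$ we have*
$$R(g)=\sum_E\langle R,\rho_E\rangle\operatorname{Tr}(T_w,E).$$
*Here $E$ runs over the simple modules of the Iwahori–Hecke algebra of $G$, and $\rho_E$ is the corresponding principal series character.*

*Proof.* The stabiliser $S=C_{\mathbf B}(g)$ is finite, and its projection to $\mathbf T$ embeds it in $\mathbf T^w$ [Lu11, §5]. For $z\in S$, let $g_z=bgb^{-1}$, where $b\in\mathbf B$ satisfies $b^{-1}F(b)=z$. The right-hand side of the proposition is
$$R(T_w)=\frac1{|\mathbf B^F|}\sum_{x\in(\mathbf Bw\mathbf B)^F}R(x)=\frac1{|S|}\sum_{z\in S}R(g_z).$$
It thus suffices to show that the character $\vartheta$ of $S$ on the stalk $\mathscr E_g$ is trivial.

To prove this we may replace $F$ by a power that is split and fixes $\mathbf T^w$ pointwise. Extend $\vartheta$ to $\mathbf T^w$. Define a character $\theta$ of $\mathbf T^F$ by
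$$\theta\big(w^{-1}(y)y^{-1}\big)=\vartheta\big(y^{-1}F(y)\big)\qquad\text{for }y\in\mathbf T\text{ with }y^{-1}F(y)\in\mathbf T^w.$$
If $\vartheta\ne1$, then $\theta\ne1$ by Lang's theorem.

Write $x\in\mathbf U\dot w\,t(x)\mathbf U$. Then $\theta(t(g_z))=\vartheta(z)\theta(t(g))$, while $R(g_z)=\vartheta(z)^{\pm1}R(g)$ for a fixed sign. Hence
$$\sum_{x\in(\mathbf Bw\mathbf B)^F}\theta(t(x))^{\mp1}R(x)\neq0 .$$
If $\theta\neq1$, this sum vanishes for every unipotent character, because a unipotent representation contains no vector on which $\mathbf B^F$ acts by $\theta^{\pm1}$. As $R$ is a combination of unipotent characters, we conclude that $\vartheta=1$. ∎

In type ${}^3D_4$ every other almost character is uniform, so no further scalars arise.
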